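\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\mathcal H^{N-1}}
\newcommand{\DM}{\mathcal{DM}^\infty}
\newcommand{\DC}{\mathcal{DC}^\infty}
\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbf F}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rt}{\tilde\rho}
\newcommand{\ut}{\tilde u}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Curl}{Curl}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Chain rules and the energy of vortex sheets]
{Chain rules for fields with measure divergence and curl,\\ and the energy of vortex sheets}
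\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish chain rule formulas for the divergence of $h(\rho)u$ and of $h(\rho)(u\otimes u-\frac12|u|^2\mathrm{Id})$, where $\rho$ has bounded variation and $u$ is a bounded field of which only the divergence and the curl are measures. We deduce that every bounded weak solution of the incompressible Euler equations whose vorticity is a measure conserves energy locally. This holds in any dimension, with no hypothesis on the set carrying the vorticity. The conclusion extends to densities of bounded variation, vacuum included. For compressible flows, dissipation can only occur on the discontinuous part of the divergence of the velocity.
\end{abstract}

\maketitle

\section{Introduction}

Let $I$ be an open interval, $\Omega\subset\R^N$ an open set, $N\ge2$, and $Q=I\times\Omega$. Smooth solutions of the incompressible Euler equations
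\begin{equation}\label{f:euler}
\partial_tu+\Div(u\otimes u)+\nabla p=f,\qquad \Div u=0\qquad\text{in }Q
\end{equation}
satisfy the local energy balance
\begin{equation}\label{f:energy}
\partial_t\frac{|u|^2}{2}+\Div\Big(\Big(\frac{|u|^2}{2}+p\Big)u\Big)=f\cdot u .
\end{equation}
The passage from \eqref{f:euler} to \eqref{f:energy} is a chain rule, and it can fail for weak solutions. We study it for vortex sheets in the widest sense, that is, for solutions whose vorticity $\Curl u:=Du-Du^T$ is a Radon measure.

We first recall what is known. The balance \eqref{f:energy} holds if the spatial increments of $u$ of step $y$ are $o(|y|^{1/3})$ in $L^3$ (see \cite{CET,DR,CCFS}). It fails for H\"older continuous solutions of any exponent below $1/3$ (see \cite{Ise}). A bounded solution with measure vorticity lies exactly on this threshold: Lemma~\ref{l:comp} below gives $\|u-u*\eta_\eps\|_{L^3}=O(\eps^{1/3})$ for a radial mollifier $\eta$, and a flat sheet does no better.

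In this critical regime, Shvydkoy \cite{Shv} proved energy conservation for classical sheets. De Rosa, Inversi and Nesi \cite{DIN} showed that no energy is dissipated on a rectifiable hypersurface where velocity and pressure have traces. For bounded solutions, \eqref{f:energy} was obtained by De Rosa and Inversi \cite{DI} when the whole gradient is a measure, and by Inversi \cite{Inv1} when its symmetric part is a measure. These results do not cover measure vorticities, since in $L^1$ the curl and the divergence do not control the remaining derivatives. For measure vorticities, the best result we know is again in \cite{Inv1}. It gives \eqref{f:energy} under the additional hypothesis that the vorticity does not charge a certain singular set of $u$, and it leaves the general case undecided.

The aim of this paper is to settle that case. We prove in Theorem~\ref{t:euler} that
\begin{quote}
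\emph{if $u\in L^\infty_\loc(Q)$ and $p,f\in L^1_\loc(Q)$ solve \eqref{f:euler}, and $\Curl u$ is a Radon measure, then \eqref{f:energy} holds.}
\end{quote}
The theorem also admits unbounded velocities whose local averages are square integrable against the vorticity. As a consequence, there is no anomalous dissipation in the inviscid limit on the torus as long as the velocity stays bounded in $L^\infty$ and the vorticity in $L^1$ (Corollary~\ref{c:visc}).

We then consider fluids with a density $\rho$ of bounded variation in space. Earlier results in this direction require Besov or continuity conditions that exclude sheets \cite{LS,FGSW}, or a velocity of bounded variation or deformation and the absence of vacuum \cite{Inv2}. In Theorem~\ref{t:density} and Corollary~\ref{c:density} only the divergence and the curl of $u$ are measures, and $\rho$ may vanish. Incompressible flows conserve energy. For barotropic flows, the dissipation is absolutely continuous with respect to the restriction of $|\Div u|$ to the discontinuity set of $u$.

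\medskip
Our starting point is the paper \cite{CD1} of Crasta and De Cicco on scalar conservation laws with discontinuous flux. Their idea is that one never needs to differentiate a composite flux $\mathbf B(x,\rho(x))$, but only to compute its divergence. This can be done when $\mathbf B(\cdot,s)$ is just a divergence--measure field, by regularizing and slicing along the level sets of $\rho$. We apply this idea to the momentum flux. Set
\[
\A(z):=z\otimes z-\tfrac12|z|^2\,\mathrm{Id},\qquad z\in\R^N.
\]
We show that $\A(u)$ is a divergence--measure field, although its entries need not have bounded variation, and that
\begin{equation}\label{f:intro}
\begin{split}
\Div\big(h(\rho)\A(u)\big)={}&h(\rt)\big(\bar u\Div u+(\Curl u)\bar u\big)\res(\Omega\setminus J_\rho)\\
&+h'(\rt)\A(\ut)\tilde D\rho+[h(\rho)\A(u)]\nu\,\hh\res J_\rho .
\end{split}
\end{equation}

In \cite{CD1} the field is assumed to have a rectifiable singular set, strong traces on it and approximate limits elsewhere. Here these assumptions are not available, and we replace them in two ways. On the level sets of $\rho$ we prove that strong traces exist. On the remaining singular set we use a representative $\bar u$ which is only a weak limit of mollifications of $u$. This is enough, because the same $\bar u$ appears when the equation is multiplied by the velocity, and $\bar u\cdot(\Curl u)\bar u=0$.

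The rotational form of the equation, the double mollification and this cancellation are already used in \cite{Inv1}, with pointwise limits. Weak limits of mollifications occur in the product rules of \cite{CF,CM}. The fact that odd singular integrals may converge weakly when pointwise convergence is out of reach was observed in \cite{MV}.

\medskip
The paper is organized as follows. Section~\ref{s:known} collects known formulas for $BV$ functions and divergence--measure fields. Section~\ref{s:chain} contains the proof of \eqref{f:intro}, and Section~\ref{s:euler} the applications to the Euler equations.

\section{Chain rules for $BV$ functions and divergence--measure fields}\label{s:known}

\subsection{Notation}
The operators $D$, $\Div$, $\Curl$ and all convolutions act on the variable $x$. We have $(\Curl u)_{ij}=\partial_ju_i-\partial_iu_j$, and the divergence of a matrix is taken by rows. We fix a radial function $\eta\in C_c^\infty(\R^N)$ with unit integral, positive in $B_{1/2}$ and zero elsewhere. For a function or a measure $g$ we write
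\[
g_\eps:=g*\eta_\eps,\qquad g_{\eps\eps}:=g*\eta_\eps*\eta_\eps,\qquad\text{where }\eta_\eps(x):=\eps^{-N}\eta(x/\eps).
\]

For a locally bounded function $g$ on $\Omega$, $S_g$ is the set of approximate discontinuity and $\tilde g$ is the approximate limit on $\Omega\setminus S_g$. We say that $g$ has \emph{one-sided limits} $g^\pm(x)$ with respect to a unit vector $\nu$ if, as $r\to0$, the functions $y\mapsto g(x+ry)$ converge in $L^1_\loc$ to $g^\pm(x)$ on $\{\pm y\cdot\nu>0\}$. We then set $[g]:=g^+-g^-$ and $g^*:=\frac12(g^++g^-)$. Outside $S_g$ we set $g^\pm=g^*=\tilde g$. In both cases $g_\eps(x)\to g^*(x)$.

\subsection{Functions of bounded variation}
Let $\rho\in BV_\loc(\Omega)\cap L^\infty_\loc(\Omega)$. The following facts can be found in \cite[Chapter~3]{AFP}. The jump set $J_\rho$ is countably $\hh$-rectifiable, with normal $\nu$, and $\hh(S_\rho\setminus J_\rho)=0$. For $h\in C^1(\R)$, Vol'pert's formula reads
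\begin{equation}\label{f:volpert}
Dh(\rho)=h'(\rt)\tilde D\rho+[h(\rho)]\nu\,\hh\res J_\rho .
\end{equation}
The diffuse part $\tilde D\rho$ vanishes on $\{\rt=0\}$ and on every set that is $\sigma$-finite for $\hh$. The coarea formula gives
\begin{equation}\label{f:coarea}
|D\rho|(B)=\int_\R\hh\big(B\cap\partial^*\{\rho>s\}\big)\,ds\qquad\text{for every Borel set }B\subset\Omega .
\end{equation}
Up to an $\hh$-null set, $J_\rho$ is covered by countably many of the reduced boundaries $\partial^*\{\rho>s\}$, with the same normal up to sign.

\subsection{Divergence--measure fields}
Let $\DM(\Omega)$ be the space of locally bounded vector fields whose divergence is a Radon measure.

\begin{theorem}[see \cite{Anz,CF} and {\cite[Lemma~4.2]{CD1}}]\label{t:DM}
Let $\F\in\DM(\Omega)$.
\begin{enumerate}
\item[(a)] $|\Div\F|\ll\hh$.
\item[(b)] If $g\in BV_\loc\cap L^\infty_\loc$, then $g\F\in\DM(\Omega)$, and locally
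\[
|\Div(g\F)|\le\|g\|_\infty|\Div\F|+\|\F\|_\infty|Dg| .
\]
\item[(c)] If $\F$ has one-sided limits $\hh$-a.e.\ on a countably $\hh$-rectifiable set $\Gamma$ with normal $\nu$, then $\Div\F\res\Gamma=[\F]\cdot\nu\,\hh\res\Gamma$.
\end{enumerate}
\end{theorem}

For comparison, we recall the formula of \cite[Corollary~4.8]{CD1}. Let $\mathcal N$ be the set where $|\Div\F|$ has positive lower $(N-1)$-density. Suppose that $\mathcal N$ is rectifiable with locally finite measure, and that $\F$ has one-sided limits on $\mathcal N$ and approximate limits elsewhere. Then
\[
\Div(h(\rho)\F)=h(\rt)\Div\F\res\big(\Omega\setminus(\mathcal N\cup J_\rho)\big)+h'(\rt)\tilde\F\cdot\tilde D\rho+[h(\rho)\F]\cdot\nu\,\hh\res(\mathcal N\cup J_\rho).
\]
The Cantor part of the Anzellotti pairing has the same form whenever $D\rho$ has no Cantor part on $S_\F$ (see \cite{CD2}).

\section{An extension to fields with measure divergence and curl}\label{s:chain}

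\subsection{Setting}
Let $\DC(\Omega)$ be the space of fields $u\in L^\infty_\loc(\Omega;\R^N)$ such that $\Div u$ and $\Curl u$ are Radon measures. Since $(\Curl u)_{ij}=\Div(u_ie_j-u_je_i)$, Theorem~\ref{t:DM} shows that $|\Curl u|\ll\hh$ and that $\DC(\Omega)$ is stable under multiplication by locally bounded $BV_\loc$ functions.

For functions of $(t,x)$ we use the following remark. Let $g\in L^1_\loc(Q)$, and let $L$ be a first order operator in $x$ with constant coefficients. If $Lg$ is a Radon measure on $Q$, then $Lg(t,\cdot)$ is a Radon measure for a.e.\ $t$, and $Lg=dt\otimes Lg(t,\cdot)$. This follows from Fatou's lemma applied to the local $L^1$ norms of $Lg_\eps(t,\cdot)$. Approximate limits and one-sided limits are always taken in $x$ at fixed $t$. Being defined through limits of averages, they can be chosen Borel on $Q$.

\subsection{The weak representative}
For $u\in L^1_\loc(Q)$ we set
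\[
M_\eps u(t,x):=\frac1{|B_\eps|}\int_{B_\eps(x)}|u(t,y)|\,dy .
\]

\begin{proposition}\label{p:weak}
Let $u\in L^2_\loc(Q;\R^N)$, and let $\sigma=dt\otimes\sigma_t$ be a Radon measure on $Q$ with $|\Div u|+|\Curl u|\le\sigma$. Assume that $M_\eps u$ is bounded in $L^2_\loc(\sigma)$ along a sequence $\eps\to0$. Then, along a subsequence, $u_{\eps\eps}$ converges weakly in $L^2_\loc(\sigma)$ to a field $\bar u$, and
\begin{equation}\label{f:pair}
u_\eps\cdot(g\sigma)_\eps\to(\bar u\cdot g)\,\sigma\quad\text{in }\mathcal D'(Q),\qquad\text{for every }g\in L^2_\loc(\sigma;\R^N).
\end{equation}
Moreover,
\begin{equation}\label{f:divA}
\Div\A(u)=\bar u\Div u+(\Curl u)\bar u .
\end{equation}
\end{proposition}

\begin{proof}
The kernel $\eta*\eta$ is bounded and vanishes outside $B_1$, so $|u_{\eps\eps}|\le|u|_{\eps\eps}\le CM_\eps u$. This gives the subsequence and $\bar u$.

Let $\phi\in C_c^\infty(Q)$. Since $\eta$ is even,
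\[
\int_Q\phi\,u_\eps\cdot(g\sigma)_\eps\,dx\,dt=\int_Q(\phi u_\eps)_\eps\cdot g\,d\sigma .
\]
The functions $(\phi u_\eps)_\eps$ are supported in a fixed compact set, and
\[
|(\phi u_\eps)_\eps-\phi u_{\eps\eps}|\le\eps\|\nabla\phi\|_\infty|u|_{\eps\eps}\le C\eps M_\eps u .
\]
Hence $(\phi u_\eps)_\eps\rightharpoonup\phi\bar u$ in $L^2(\sigma)$, and \eqref{f:pair} follows.

For fields that are smooth in $x$, a direct computation gives
\[
\Div\A(u_\eps)=u_\eps(\Div u)_\eps+(\Curl u)_\eps\,u_\eps .
\]
We have $\A(u_\eps)\to\A(u)$ in $L^1_\loc(Q)$. The measures $\Div u$ and $\Curl u$ have bounded densities with respect to $\sigma$, so \eqref{f:pair} applies to each component of the right-hand side. We obtain \eqref{f:divA}.
\end{proof}

If $u$ is locally bounded, the assumption on $M_\eps u$ always holds, and $u_{\eps\eps}\to\bar u$ weakly$^*$ in $L^\infty_\loc(\sigma)$. In that case $\bar u=u^*$ at $\sigma$-a.e.\ point where $u^*$ is defined.

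\subsection{Traces on level sets}

\begin{lemma}\label{l:comp}
Let $u\in\DC(\Omega)$, let $K\subset\Omega$ be compact, and let $\eps<\mathrm{dist}(K,\partial\Omega)$. Then
\[
\|u-u_\eps\|_{L^1(K)}\le C\eps\,\big(|\Div u|+|\Curl u|\big)(K+B_\eps).
\]
In particular, a family that is locally bounded in $L^\infty$, and whose divergences and curls have locally bounded mass, is relatively compact in $L^1_\loc$.
\end{lemma}

\begin{proof}
Let $G$ be the fundamental solution of the Laplacian and set $H:=G-G*\eta_\eps$. By the mean value property, $H$ vanishes outside $B_{\eps/2}$. By scaling, $\|\nabla H\|_{L^1}=C\eps$. Since $\Delta u_i=\sum_j\partial_j(\Curl u)_{ij}+\partial_i\Div u$, we have
\[
u_i-(u_i)_\eps=\Delta H*u_i=\sum_j\partial_jH*(\Curl u)_{ij}+\partial_iH*\Div u .
\]
The estimate follows. For fixed $\eps$ the mollified family is compact, which gives the last assertion.
\end{proof}

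\begin{proposition}\label{p:traces}
Let $u\in\DC(\Omega)$ and let $E$ be a set of locally finite perimeter in $\Omega$, with inner normal $\nu$. Then $u$ has one-sided limits with respect to $\nu(x)$ at $\hh$-a.e.\ $x\in\partial^*E$.
\end{proposition}

\begin{proof}
The field $w:=\chi_Eu$ belongs to $\DC(\Omega)$. Let $\mu:=(\Div w,\Curl w)$. By the Besicovitch differentiation theorem, for $\hh$-a.e.\ $x\in\partial^*E$ there is a vector $\xi$ such that
\[
\big|\,\mu-\xi\,|D\chi_E|\,\big|(B_r(x))=o(r^{N-1}).
\]
Fix such a point and set $w^r(y):=w(x+ry)$. By De Giorgi's blow-up theorem, the measures $(\Div w^r,\Curl w^r)$ have locally bounded mass and converge to $\xi\,\hh\res\nu^\perp$. By Lemma~\ref{l:comp}, the family $w^r$ is relatively compact in $L^1_\loc(\R^N)$ as $r\to0$. Every limit point $w^0$ satisfies
\begin{equation}\label{f:blow}
w^0=0\ \text{ on }\{y\cdot\nu<0\},\qquad(\Div w^0,\Curl w^0)=\xi\,\hh\res\nu^\perp .
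\end{equation}

The difference of two solutions of \eqref{f:blow} is harmonic in $\R^N$ and vanishes on a half-space, so it is zero. Hence the whole family $w^r$ converges. The conditions \eqref{f:blow} are invariant under dilations and under translations parallel to $\nu^\perp$. By uniqueness so is $w^0$, which is therefore constant on $\{y\cdot\nu>0\}$. The rescaled sets $(E-x)/r$ converge to this half-space, so the constant is $u^+(x)$. The same argument for $\Omega\setminus E$ gives $u^-(x)$.
\end{proof}

\begin{corollary}\label{c:traces}
Let $u\in\DC(\Omega)$ and $\rho\in BV_\loc(\Omega)\cap L^\infty_\loc(\Omega)$. Then $u$ has one-sided limits $\hh$-a.e.\ on $J_\rho$, and $|\tilde D\rho|(S_u)=0$.
\end{corollary}

\begin{proof}
The first assertion follows from Proposition~\ref{p:traces} applied to countably many superlevel sets of $\rho$.

For the second, let $\Theta$ be the set where $|\Div u|+|\Curl u|$ has positive upper $(N-1)$-density. It is $\sigma$-finite for $\hh$ by \cite[Theorem~2.56]{AFP}, so $|\tilde D\rho|(\Theta)=0$. If $u$ has one-sided limits at $x\notin\Theta$, its blow-up at $x$ has zero divergence and curl. The blow-up is then harmonic, so $u^+(x)=u^-(x)$ and $x\notin S_u$. By Proposition~\ref{p:traces}, $S_u\setminus\Theta$ meets every reduced boundary in an $\hh$-null set. The coarea formula \eqref{f:coarea} gives $|D\rho|(S_u\setminus\Theta)=0$.
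\end{proof}

\subsection{The chain rule}
We make the following assumptions:
\begin{enumerate}
\item[(i)] $\rho\in L^\infty_\loc(Q)$ and $u\in L^\infty_\loc(Q;\R^N)$;
\item[(ii)] $D\rho$, $\Div u$ and $\Curl u$ are Radon measures on $Q$.
\end{enumerate}
We set
\begin{gather*}
\sigma:=|D\rho|+|\Div u|+|\Curl u|,\qquad\lambda:=dt\otimes(\hh\res J_{\rho(t)}),\\
J:=\{(t,x):x\in J_{\rho(t)}\},\qquad S:=\{(t,x):x\in S_{u(t)}\},
\end{gather*}
and we let $\bar u$ be given by Proposition~\ref{p:weak}. Since $\sigma_t\ll\hh$, the limit $\rt$ exists $\sigma$-a.e.\ outside $J$, and $\sigma\res J=\alpha\lambda$ with $\alpha\ge|[\rho]|>0$.

\begin{theorem}\label{t:chain}
Assume \textup{(i)} and \textup{(ii)}, and let $h\in C^1(\R)$. Then $|\tilde D\rho|(S)=0$, the limits $u^\pm$ exist $\lambda$-a.e., and, as measures on $Q$,
\begin{align}
\Div(h(\rho)u)={}&h(\rt)\Div u\res(Q\setminus J)+h'(\rt)\,\ut\cdot\tilde D\rho+[h(\rho)u]\cdot\nu\,\lambda,\label{f:chain1}\\
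\Div(h(\rho)\A(u))={}&h(\rt)\big(\bar u\Div u+(\Curl u)\bar u\big)\res(Q\setminus J)\notag\\
&+h'(\rt)\A(\ut)\tilde D\rho+[h(\rho)\A(u)]\nu\,\lambda .\label{f:chain2}
\end{align}
Both measures are locally bounded by a constant times $\sigma$.
\end{theorem}

\begin{proof}
The first two assertions are Corollary~\ref{c:traces} at a.e.\ time. Fix such a time. Let $g:=h(\rho(t))$, and let $\F$ be either $u(t)$ or a row of $\A(u(t))$. By \eqref{f:divA}, we may assume that $\F\in\DM(\Omega)$. For $\phi\in C_c^\infty(\Omega)$ we have
\[
-\int g_\eps\,\F\cdot\nabla\phi\,dx=\int\phi\,g_\eps\,d\Div\F+\int(\phi\F)_\eps\cdot dDg .
\]
We know that $g_\eps\to g^*$ $\hh$-a.e., hence $|\Div\F|$-a.e. By Corollary~\ref{c:traces}, $(\phi\F)_\eps\to\phi\F^*$ $|Dg|$-a.e. Dominated convergence gives
\[
\Div(g\F)=g^*\Div\F+\F^*\cdot Dg .
\]
Outside $J_{\rho(t)}$, formula \eqref{f:volpert} turns the right-hand side into $h(\rt)\Div\F+h'(\rt)\tilde\F\cdot\tilde D\rho$. On $J_{\rho(t)}$, by Theorem~\ref{t:DM}(c), its density with respect to $\hh$ is
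\[
\big(g^*[\F]+\F^*[g]\big)\cdot\nu=[g\F]\cdot\nu .
\]
It remains to integrate in $t$ and to use \eqref{f:divA}. The last assertion follows from Theorem~\ref{t:DM}(b).
\end{proof}

\section{Applications to the Euler equations}\label{s:euler}

\subsection{Constant density}

\begin{theorem}\label{t:euler}
Let $3\le q\le\infty$, with conjugate exponent $q'$. Let $u\in L^q_\loc(Q)$ and $p,f\in L^{q'}_\loc(Q)$ solve \eqref{f:euler} in the sense of distributions. Assume that $\Curl u$ is a Radon measure on $Q$ and that
\begin{equation}\label{f:H}
\liminf_{\eps\to0}\int_K(M_\eps u)^2\,d|\Curl u|<\infty\qquad\text{for every compact set }K\subset Q .
\end{equation}
Then the local energy balance \eqref{f:energy} holds. For $q=\infty$, condition \eqref{f:H} is automatically satisfied.
\end{theorem}

\begin{proof}
The statement is local. After shrinking $Q$, we may apply Proposition~\ref{p:weak} with $\sigma=|\Curl u|$. Write $\Curl u=W\sigma$, where $W$ is a bounded field of skew-symmetric matrices. Set $P:=p+\frac12|u|^2$, which belongs to $L^{q'}_\loc$ because $q\ge3$. By \eqref{f:divA}, the momentum equation reads
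\[
\partial_tu+\nabla P=f-(W\bar u)\sigma .
\]
In particular $u_\eps$ is absolutely continuous in time, locally uniformly in $x$. We mollify the equation and multiply it by $u_\eps$. Since $\Div u_\eps=0$,
\begin{equation}\label{f:moll}
\partial_t\frac{|u_\eps|^2}{2}+\Div(P_\eps u_\eps)=f_\eps\cdot u_\eps-u_\eps\cdot\big((W\bar u)\sigma\big)_\eps .
\end{equation}
We have $|u_\eps|^2\to|u|^2$, $P_\eps u_\eps\to Pu$ and $f_\eps\cdot u_\eps\to f\cdot u$ in $L^1_\loc$. Now apply \eqref{f:pair} with $g=W\bar u\in L^2_\loc(\sigma)$. Along the subsequence that defines $\bar u$, the product $u_\eps\cdot((W\bar u)\sigma)_\eps$ converges to $(\bar u\cdot W\bar u)\sigma$. This measure is zero because $W$ is skew-symmetric.
\end{proof}

\begin{remark}
On $\T^2$, condition \eqref{f:H} holds if $\Curl u\in L^3_tL^{3/2}_x$, since then $u\in L^3_tL^6_x$. Thus Theorem~\ref{t:euler} contains the criterion of \cite{CLNS}. Some condition besides the finiteness of $|\Curl u|$ is necessary, because there are planar solutions with integrable vorticity that do not conserve energy \cite{BCK}. We make no claim about Delort's solutions \cite{Del} when they violate \eqref{f:H}.
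\end{remark}

The next statement holds in any dimension. In the plane, results without the bound on the velocity are known under a sign condition on the singular part of the vorticity (see \cite{DP}).

\begin{corollary}\label{c:visc}
Let $u^j$ be Leray--Hopf solutions of the unforced Navier--Stokes equations on $[0,T]\times\T^N$, with viscosities $\mu_j\to0$ and initial data converging in $L^2$. If
\[
\sup_j\big(\|u^j\|_{L^\infty((0,T)\times\T^N)}+\|\Curl u^j\|_{L^1((0,T)\times\T^N)}\big)<\infty,
\]
then $\mu_j\int_0^T\int_{\T^N}|\nabla u^j|^2\,dx\,dt\to0$.
\end{corollary}

\begin{proof}
It suffices to prove the claim along a subsequence. By Lemma~\ref{l:comp}, $\|u^j-u^j_\eps\|_{L^1((0,T)\times\T^N)}\le C\eps$. For fixed $\eps$, the equation shows that the fields $u^j_\eps$ are equicontinuous on $[0,T]\times\T^N$. Hence, along a subsequence, $u^j\to u$ in $L^2((0,T)\times\T^N)$ and $u^j(t)\rightharpoonup u(t)$ in $L^2(\T^N)$ for every $t\in[0,T]$.

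The limit is a bounded, weakly continuous solution of \eqref{f:euler} with $f=0$, and $\sigma=|\Curl u|$ has finite mass. We may assume that $u_{\eps\eps}\to\bar u$ weakly$^*$ in $L^\infty(\sigma)$. Integrating \eqref{f:moll} over $(0,T)\times\T^N$, we get
\[
\tfrac12\|u_\eps(T)\|_{L^2}^2-\tfrac12\|u_\eps(0)\|_{L^2}^2=-\int u_{\eps\eps}\cdot W\bar u\,d\sigma\to0 .
\]
Thus $\|u(T)\|_{L^2}=\|u(0)\|_{L^2}$. The energy inequality and the weak lower semicontinuity of the norm give
\[
\limsup_j\ \mu_j\int_0^T\!\!\int_{\T^N}|\nabla u^j|^2\,dx\,dt\le\tfrac12\|u(0)\|_{L^2}^2-\tfrac12\|u(T)\|_{L^2}^2=0 .\qedhere
\]
\end{proof}

In a bounded domain one must also exclude a flux of energy through the boundary. As in \cite{DI}, this follows from a strong normal trace, which Proposition~\ref{p:traces} provides.

\begin{corollary}\label{c:boundary}
Let $\Omega$ be a bounded Lipschitz domain. Let $u\in L^\infty(Q)$ and $p\in L^1(I;L^\infty(\Omega))$ solve \eqref{f:euler} with $f=0$ and $|\Curl u|(Q)<\infty$. Assume that $u$ is tangent to $\partial\Omega$, in the sense that its extension by zero is divergence free. Then $\int_\Omega|u(t,x)|^2dx$ is constant for a.e.\ $t$.
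\end{corollary}

\begin{proof}
Since $\Omega$ is Lipschitz, there is $c>0$ such that $(\chi_\Omega)_\eps\le1-2c$ outside $\Omega$ for small $\eps$. Choose a smooth function $\zeta$ with $\zeta=0$ on $[0,1-c]$ and $\zeta(1)=1$. The functions $\psi^\eps:=\zeta((\chi_\Omega)_\eps)$ belong to $C_c^\infty(\Omega)$, converge boundedly to $1$ in $\Omega$, and have gradients bounded in $L^1$.

For a.e.\ $t$ the measures $\Curl(\psi^\eps u(t))$ therefore have bounded mass, so the extension of $u(t)$ by zero belongs to $\DC(\R^N)$. By Proposition~\ref{p:traces} and Theorem~\ref{t:DM}(c), it has one-sided limits with $u^\pm\cdot\nu=0$ at $\hh$-a.e.\ point of $\partial\Omega$. Consequently
\[
\int|u(t)\cdot\nabla\psi^\eps|\,dx\le C\int_{\partial\Omega}\int\eta_\eps(x-y)\,|u(t,x)\cdot\nu(y)|\,dx\,d\hh(y)\to0,
\]
with a bound independent of $t$ and $\eps$. We conclude by testing \eqref{f:energy} with $\varphi(t)\psi^\eps(x)$, where $\varphi\in C_c^\infty(I)$, and letting $\eps\to0$.
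\end{proof}

\subsection{Variable density}
We now consider distributional solutions of
\begin{equation}\label{f:density}
\partial_t\rho+\Div(\rho u)=0,\qquad\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla p=\rho f .
\end{equation}
We keep the notation of Theorem~\ref{t:chain}. In addition to (i) and (ii), we assume:
\begin{enumerate}
\item[(iii)] $\rho\ge0$, $f\in L^1_\loc(Q)$, and $|p|\le C_K\rho$ a.e.\ on every compact set $K\subset Q$.
\end{enumerate}
If $\rho$ is bounded away from zero, the last condition just says that $p$ is locally bounded. Let
\[
\Sigma:=\{(t,x)\in S:\ \rho^+\rho^->0\}
\]
be the set of discontinuity points of the velocity that have no vacuum on either side.

\begin{theorem}\label{t:density}
Let $(\rho,u,p)$ solve \eqref{f:density} and satisfy \textup{(i)--(iii)}. Then there is $\bar p\in L^\infty_\loc(\sigma)$, equal to $\tilde p$ at $\sigma$-a.e.\ point where the latter exists, such that
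\begin{equation}\label{f:kinetic}
\partial_t\frac{\rho|u|^2}{2}+\Div\Big(\Big(\frac{\rho|u|^2}{2}+p\Big)u\Big)=\rho f\cdot u+\bar p\,\Div u\res(Q\setminus S)+\mathcal R .
\end{equation}
Here $\mathcal R$ is a Radon measure with $\mathcal R\ll|\Div u|\res\Sigma$.
\end{theorem}

\begin{proof}
\textsl{Step 1: regularization.}
Set $m:=\rho u$ and $P:=p+\frac12\rho|u|^2$. By Theorem~\ref{t:chain} we can write
\[
\Div u=a\sigma,\quad\Curl u=W\sigma,\quad D\rho=n\sigma,\quad\Div m=k\sigma,\quad\Div(\rho\A(u))=\ell\sigma,
\]
with locally bounded densities. The system \eqref{f:density} becomes
\[
\partial_t\rho=-k\sigma,\qquad\partial_tm+\nabla P=\rho f-\ell\sigma .
\]
We use density-weighted averages, as in \cite{LS}:
\[
r^\eps:=\rho_\eps+\eps,\qquad v^\eps:=\frac{m_\eps}{r^\eps},\qquad\pi^\eps:=\frac{P_\eps}{r^\eps}.
\]
By (i) and (iii), $v^\eps$ and $\pi^\eps$ are locally bounded, uniformly in $\eps$. We have
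\[
\partial_t\frac{|m_\eps|^2}{2r^\eps}=v^\eps\cdot\partial_tm_\eps-\frac{|v^\eps|^2}{2}\partial_t\rho_\eps,\qquad r^\eps\Div v^\eps=(k\sigma)_\eps-v^\eps\cdot(n\sigma)_\eps .
\]
Therefore
\begin{multline}\label{f:favre}
\partial_t\frac{r^\eps|v^\eps|^2}{2}+\Div(P_\eps v^\eps)-v^\eps\cdot(\rho f)_\eps\\
=\pi^\eps\big((k\sigma)_\eps-v^\eps\cdot(n\sigma)_\eps\big)+\frac{|v^\eps|^2}{2}(k\sigma)_\eps-v^\eps\cdot(\ell\sigma)_\eps .
\end{multline}
Now $v^\eps\to u$ a.e.\ on $\{\rho>0\}$, while $P=0$ a.e.\ on $\{\rho=0\}$. Hence the left-hand side of \eqref{f:favre} converges in $\mathcal D'(Q)$ to $\partial_t(\frac12\rho|u|^2)+\Div(Pu)-\rho f\cdot u$.

Tested with $\phi\in C_c^\infty(Q)$, the right-hand side equals $\int\phi F^\eps\,d\sigma+O(\eps)$, where
\begin{equation}\label{f:F}
F^\eps(t,y):=\int_{B_{1/2}}\eta(z)\Big\{\pi^\eps(k-v^\eps\cdot n)+\frac{|v^\eps|^2}{2}k-v^\eps\cdot\ell\Big\}\,dz .
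\end{equation}
In this formula $\pi^\eps$ and $v^\eps$ are evaluated at $(t,y+\eps z)$, and $k$, $n$, $\ell$ at $(t,y)$. We pass to a subsequence of the one defining $\bar u$, along which $F^\eps\to F$ and $p_{\eps\eps}\to\bar p$ weakly$^*$ in $L^\infty_\loc(\sigma)$.

Let $Z:=\Sigma\cap\{a\ne0\}$, so that $\sigma\res Z\ll|\Div u|\res\Sigma$. The theorem follows, with $\mathcal R=F\sigma\res Z$, once we show that
\begin{equation}\label{f:claim}
F=\bar p\,a\,\chi_{Q\setminus S}\qquad\sigma\text{-a.e.\ on }Q\setminus Z .
\end{equation}
All pointwise statements in the next steps hold $\sigma$-a.e.

\medskip\noindent
\textsl{Step 2: the set $J\setminus Z$.}
On $J$ we have $\alpha a=[u]\cdot\nu$ by Theorem~\ref{t:DM}(c). In particular $a=0$ on $J\setminus S$, so the right-hand side of \eqref{f:claim} vanishes on $J$.

At a point of $J\setminus Z$, either $[u]\cdot\nu=0$ or one of $\rho^\pm$ is zero. In both cases there is a number $c$ such that
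\begin{equation}\label{f:c}
\rho^+u^+\cdot\nu=c\rho^+,\qquad\rho^-u^-\cdot\nu=c\rho^- .
\end{equation}
Theorem~\ref{t:chain} then gives
\[
\alpha n=[\rho]\nu,\qquad\alpha k=c[\rho],\qquad\alpha\ell=c[m]-\tfrac12\big[\rho|u|^2\big]\nu .
\]

For $|z|<1/2$, let $\theta(z):=\int_{\{w\cdot\nu<z\cdot\nu\}}\eta(w)\,dw\in(0,1)$. This function is uniformly distributed on $(0,1)$ under the probability measure $\eta(z)\,dz$. Put
\[
\rho_\theta:=\theta\rho^++(1-\theta)\rho^->0,\qquad m_\theta:=\theta m^++(1-\theta)m^-,\qquad v_\theta:=m_\theta/\rho_\theta .
\]
Then $v^\eps(t,y+\eps z)\to v_{\theta(z)}$, and $v_\theta\cdot\nu=c$ by \eqref{f:c}. The coefficient of $\pi^\eps$ in \eqref{f:F} therefore tends to zero. Since
\[
\frac{d}{d\theta}\frac{|m_\theta|^2}{2\rho_\theta}=v_\theta\cdot[m]-\frac{|v_\theta|^2}{2}[\rho],
\]
the other two terms give
\[
\alpha\lim_{\eps\to0}F^\eps=c\int_0^1\Big(\frac12\big[\rho|u|^2\big]-\frac{d}{d\theta}\frac{|m_\theta|^2}{2\rho_\theta}\Big)d\theta=0 .
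\]
The last equality also holds when $\rho^+$ or $\rho^-$ vanishes, because $|m_\theta|^2/\rho_\theta\le C\rho_\theta$. Thus $F=0$ on $J\setminus Z$.

\medskip\noindent
\textsl{Step 3: points outside $J$ with $\rt=0$.}
Here $n=0$, and Theorem~\ref{t:chain} gives $k=0$ and $\ell=0$. Hence $F^\eps=0$. Moreover $\bar p=0$ by (iii), so \eqref{f:claim} holds.

\medskip\noindent
\textsl{Step 4: points outside $J\cup S$ with $\rt>0$.}
Here $\bar u=\ut$, and
\[
k=\rt a+\ut\cdot n,\qquad\ell=\rt(a\ut+W\ut)+\A(\ut)n .
\]
Uniformly on $B_{\eps/2}(y)$ we have $v^\eps\to\ut$ and $\rt\pi^\eps-p_\eps\to\frac12\rt|\ut|^2$. Using $\ut\cdot W\ut=0$ and $\ut\cdot\A(\ut)n=\frac12|\ut|^2\,\ut\cdot n$, we find
\[
k-v^\eps\cdot n\to\rt a,\qquad\frac{|v^\eps|^2}{2}k-v^\eps\cdot\ell\to-\frac12\rt|\ut|^2a .
\]
Therefore $F^\eps-p_{\eps\eps}\,a\to0$ pointwise and boundedly, and $F=\bar p\,a$.

\medskip\noindent
\textsl{Step 5: points of $S\setminus(J\cup Z)$ with $\rt>0$.}
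Here $a=0$ by the definition of $Z$, and $n=0$ because $|\tilde D\rho|(S)=0$. Theorem~\ref{t:chain} gives $k=0$ and $\ell=\rt\,W\bar u$. Since $\rho$ has a positive approximate limit, $v^\eps-u_\eps\to0$ uniformly on $B_{\eps/2}(y)$. Hence
\[
F^\eps+\rt\,u_{\eps\eps}\cdot W\bar u\to0
\]
pointwise and boundedly. Taking weak$^*$ limits, we obtain $F=-\rt\,\bar u\cdot W\bar u=0$. This completes the proof of \eqref{f:claim}.
\end{proof}

\begin{corollary}\label{c:density}
Let $(\rho,u,p)$ be as in Theorem~\ref{t:density}.
\begin{enumerate}
\item[(a)] Suppose that $\Div u=0$ or, more generally, that $\Div u$ is concentrated on $\{\rho^+\rho^-=0\}$. Then
\[
\partial_t\frac{\rho|u|^2}{2}+\Div\Big(\Big(\frac{\rho|u|^2}{2}+p\Big)u\Big)=\rho f\cdot u .
\]
\item[(b)] Suppose that $p=\rho e'(\rho)-e(\rho)$, where $e\in C^1([0,\infty))$ and $e(0)=0$. Then the dissipation
\[
\mathcal D:=\rho f\cdot u-\partial_t\Big(\frac{\rho|u|^2}{2}+e(\rho)\Big)-\Div\Big(\Big(\frac{\rho|u|^2}{2}+e(\rho)+p\Big)u\Big)
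\]
is a Radon measure, and $\mathcal D\ll|\Div u|\res\Sigma$. In particular, $\mathcal D=0$ if $\Div u\in L^1_\loc(Q)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) We have $|\Div u|(\Sigma)=0$, so $\mathcal R=0$. A point of $\{\rho^+\rho^-=0\}\setminus S$ either lies in $J\setminus S$, where $a=0$, or satisfies $\rt=0$, where $\bar p=0$. Hence the term with $\bar p$ in \eqref{f:kinetic} vanishes as well.

(b) We pass to the limit in $\partial_te(\rho_\eps)=-e'(\rho_\eps)(k\sigma)_\eps$, moving the convolution as in \eqref{f:F}. This gives $\partial_te(\rho)=-\hat e\,k\sigma$, where
\[
\hat e=e'(\rt)\ \text{ outside }J,\qquad\hat e=\int_0^1e'(\rho_\theta)\,d\theta=\frac{[e(\rho)]}{[\rho]}\ \text{ on }J .
\]
Applying \eqref{f:chain1} with $h(s)=s$ and with $h=e$, we obtain
\[
\partial_te(\rho)+\Div(e(\rho)u)=-\tilde p\,\Div u\res(Q\setminus J)+\big([e(\rho)u]-\hat e\,[\rho u]\big)\cdot\nu\,\lambda .
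\]
On $J\setminus Z$ the last term vanishes, by \eqref{f:c} and $e(0)=0$. Outside $J\cup Z$ we have $\tilde p\,a=\bar p\,a\,\chi_{Q\setminus S}$, because at points of $S\setminus(J\cup Z)$ either $a=0$ or $\rt=0$. Adding \eqref{f:kinetic}, we see that $\mathcal D$ is absolutely continuous with respect to $\sigma$ and concentrated on $Z$. The final assertion holds because $S$ is Lebesgue negligible.
\end{proof}

\begin{remark}
Part (a) covers two incompressible fluids separated by an interface of finite perimeter. It also covers a liquid surrounded by vacuum, with $u$ and $p$ extended by zero. Part (b) covers the pressure laws $p=\rho^\gamma$ with $\gamma>1$. The measure $|\Div u|\res\Sigma$ cannot be replaced by zero there, since shocks dissipate energy.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

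\bibitem{Anz} G. Anzellotti, Pairings between measures and bounded functions and compensated compactness, \emph{Ann. Mat. Pura Appl.} 135 (1983), 293--318.

\bibitem{BCK} E. Bru\`e, M. Colombo, A. Kumar, Flexibility of two-dimensional Euler flows with integrable vorticity, arXiv:2408.07934.

\bibitem{CF} G.-Q. Chen, H. Frid, Divergence-measure fields and hyperbolic conservation laws, \emph{Arch. Ration. Mech. Anal.} 147 (1999), 89--118.

\bibitem{CCFS} A. Cheskidov, P. Constantin, S. Friedlander, R. Shvydkoy, Energy conservation and Onsager's conjecture for the Euler equations, \emph{Nonlinearity} 21 (2008), 1233--1252.

\bibitem{CLNS} A. Cheskidov, M. C. Lopes Filho, H. J. Nussenzveig Lopes, R. Shvydkoy, Energy conservation in two-dimensional incompressible ideal fluids, \emph{Comm. Math. Phys.} 348 (2016), 129--143.

\bibitem{CM} G. E. Comi, V. Magnani, The Gauss--Green theorem in stratified groups, \emph{Adv. Math.} 360 (2020), 106916.

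\bibitem{CET} P. Constantin, W. E, E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994), 207--209.

\bibitem{CD1} G. Crasta, V. De Cicco, On the chain rule formulas for divergences and applications to conservation laws, \emph{Nonlinear Anal.} 153 (2017), 275--293. Statements are numbered as in the 2016 arXiv version.

\bibitem{CD2} G. Crasta, V. De Cicco, Anzellotti's pairing theory and the Gauss--Green theorem, \emph{Adv. Math.} 343 (2019), 935--970.

\bibitem{Del} J.-M. Delort, Existence de nappes de tourbillon en dimension deux, \emph{J. Amer. Math. Soc.} 4 (1991), 553--586.

\bibitem{DI} L. De Rosa, M. Inversi, Dissipation in Onsager's critical classes and energy conservation in $BV\cap L^\infty$ with and without boundary, \emph{Comm. Math. Phys.} 405 (2024).

\bibitem{DIN} L. De Rosa, M. Inversi, M. Nesi, Dissipation for codimension 1 singular structures in the incompressible Euler equations, preprint, 2024.

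\bibitem{DP} L. De Rosa, J. Park, No anomalous dissipation in two-dimensional incompressible fluids, arXiv:2403.04668.

\bibitem{DR} J. Duchon, R. Robert, Inertial energy dissipation for weak solutions of incompressible Euler and Navier--Stokes equations, \emph{Nonlinearity} 13 (2000), 249--255.

\bibitem{FGSW} E. Feireisl, P. Gwiazda, A. \'Swierczewska-Gwiazda, E. Wiedemann, Regularity and energy conservation for the compressible Euler equations, \emph{Arch. Ration. Mech. Anal.} 223 (2017), 1375--1395.

\bibitem{Inv1} M. Inversi, Fine dissipative properties of Euler solutions with measure first derivatives, arXiv:2510.10704.

\bibitem{Inv2} M. Inversi, Dissipative structures in compressible inviscid fluids, arXiv:2605.07691.

\bibitem{Ise} P. Isett, A proof of Onsager's conjecture, \emph{Ann. of Math.} 188 (2018), 871--963.

\bibitem{LS} T. M. Leslie, R. Shvydkoy, The energy balance relation for weak solutions of the density-dependent Navier--Stokes equations, \emph{J. Differential Equations} 261 (2016), 3719--3733.

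\bibitem{MV} P. Mattila, J. Verdera, Convergence of singular integrals with general measures, \emph{J. Eur. Math. Soc.} 11 (2009), 257--271.

\bibitem{Shv} R. Shvydkoy, On the energy of inviscid singular flows, \emph{J. Math. Anal. Appl.} 349 (2009), 583--595.

\end{thebibliography}

\end{document}
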